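\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}
\newenvironment{stated}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\w}{\mathfrak w}
\newcommand{\fa}{\mathfrak a}
\newcommand{\gal}{\mathfrak{gal}}

\title{Reducibility and the Galois groupoid of a vector field}
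\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a necessary and sufficient condition, read on the Galois groupoid, for a solution of an algebraic differential equation to be obtained from linear equations and equations of order at most $d$, compositions and implicit functions being allowed. For this notion of reducibility, it answers a question of Painlev\'e in every order. We deduce a specialization theorem for reducibility and a stronger form of the irreducibility of the Painlev\'e equations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Differential Galois theories and reducibility}

The theory of Picard and Vessiot turns an integration problem into a property of a group: a linear equation is solvable by quadratures if and only if its Galois group is virtually solvable \cite{Kolchin}. J.~Drach \cite{Drach} and E.~Vessiot \cite{Vessiot} sought the same for nonlinear equations. Rigorous definitions came from H.~Umemura \cite{Umemura} and B.~Malgrange \cite{Malgrange}. Malgrange's Galois groupoid is an algebraic Lie pseudogroup, usually of infinite dimension.

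For P.~Painlev\'e \cite{Stockholm}, a solution is reducible if it is reached by a finite succession of algebraic, linear and first order equations and of abelian functions. K.~Nishioka and H.~Umemura later made this notion precise. Painlev\'e himself found it too narrow, and asked how irreducibility is related to Drach's group (see \cite{Painleve} and the introduction of \cite{CD}). G.~Casale proved one implication in order two: an equation whose groupoid is the full volume-preserving one is irreducible \cite{CasaleP1,CasaleNU}. The converse fails for the Nishioka--Umemura notion. Picard's case of the sixth Painlev\'e equation is irreducible, although its groupoid has finite dimension (see \cite[\S5.2]{CD}). Its solutions, however, satisfy
\[
\int_\infty^{u}\frac{dz}{\sqrt{z(z-1)(z-t)}}=a\,\varpi_1(t)+b\,\varpi_2(t),
\]
where $\varpi_1,\varpi_2$ are the periods. They come from linear equations through the implicit function theorem. We show that once implicit functions are admitted, the groupoid gives an exact criterion.

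The closest earlier results are the following. In codimension one, M.~Singer \cite{Singer92} and Casale \cite{Casale06} characterized the foliations with Liouvillian or Riccati type first integrals. Casale studied integrability by quadratures in higher codimension \cite{CasaleMR,CasaleL}. Implicitly elementary functions are treated by R.~Risch \cite{Risch} and by R.~Jaoui and J.~Kirby \cite{JK}. The reduction of linear equations to lower order, without implicit functions, is studied in \cite{Singer85,FJN}. Finally, Casale and D.~Davy \cite{CD} proved that the size of the groupoid is semicontinuous in families, and computed the groupoids of the Painlev\'e equations for very general parameters.

\subsection{The results}

We work with germs of holomorphic functions, in any number of variables and at any point. Consider three kinds of integration, each of which produces the components of $y$ or $Y$ from the coefficients of the system:
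\begin{itemize}
\item[(Q)] $dy=\omega$, where $y$ is a function and $\omega$ a one-form;
\item[(Lin)] $dY=\Omega Y$, where $Y$ is an invertible matrix and $\Omega$ a matrix of one-forms;
\item[(O$_d$)] $dy=\sum_j f_j(x,y)\,dx_j$, where $y=(y_1,\dots,y_e)$ and $e\le d$.
\end{itemize}

\begin{definition}\label{classes}
Each of the following \emph{classes} is the smallest set of germs that contains the polynomials and is stable under composition, under the implicit function theorem, and under the integrations it allows:
\begin{itemize}
\item $\cQ$ allows (Q);
\item $\cO_d$, for $d\ge1$, allows (Q) and (O$_d$);
\item $\cR_d$, for $d\geq 0$, allows (Q), (Lin) and (O$_d$).
\end{itemize}
A germ of submanifold of an algebraic variety is \emph{of class} $\cC$ if, in an affine chart, it is parametrized by an embedding with components in $\cC$.
\end{definition}

The letter $\cC$ always denotes one of these classes. The class $\cR_0$ contains the abelian functions, the modular functions and Picard's solutions. Near a general point, $\cR_1$ contains every meromorphic function built by the Nishioka--Umemura operations. Changes of the independent variable are allowed in all classes.

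The systems above prescribe \emph{all} the partial derivatives of the unknown, and this is essential. If linear equations could be integrated in one variable with the others as parameters, composition would produce the monodromy of Fuchs's equation, and hence every solution of $P_{\rm VI}$.

A solution of a rational system $y'=A(t,y)$ is a leaf $L$ of an algebraic foliation. To any leaf we attach a Lie algebra $\gal(L)$ of formal vector fields in $q$ variables, where $q$ is the codimension of $L$ in its Zariski closure. For a very general leaf of a foliation without rational first integrals, it is the transverse Lie algebra of the Galois groupoid.

Let $W_n$, $S_n$, $H_n$, $K_n$ be Cartan's simple algebras of all, divergence-free, Hamiltonian and contact formal vector fields in $n$ variables. For a simple Lie algebra $\s$, let $\delta(\s)$ be the least codimension of a proper open subalgebra.

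\begin{stated}{Theorem \ref{main}}
Let $L$ be a leaf of an algebraic foliation.
\begin{enumerate}
\item $L$ is of class $\cR_d$ if and only if none of $W_n,S_n,H_n,K_n$ with $n>d$ is a closed subquotient of $\gal(L)$.
\item $L$ is of class $\cO_d$ if and only if $\delta(\s)\le d$ for every simple closed subquotient $\s$ of $\gal(L)$.
\item $L$ is of class $\cQ$ if and only if $\gal(L)$ has no simple closed subquotient.
\end{enumerate}
\end{stated}

When the condition holds, the proof performs the integration, and the only auxiliary variables it needs come from the variational equations. In particular, a Zariski dense solution of a system of order $n$ fails to reduce to linear equations and equations of lower order exactly when its algebra is primitive and infinite-dimensional (Corollary \ref{primitive}). This happens for every $n$ (Proposition \ref{strict}).

The next result shows that reducibility itself, and not only the size of the groupoid, behaves well under specialization.

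\begin{stated}{Theorem \ref{special}}
Let $\F$ be a foliation on a smooth irreducible variety $M$, and let $\Sigma$ be the set of points whose leaf is of class $\cC$. Either $\Sigma=M$, or $\Sigma$ lies in a countable union of proper subvarieties. If one Zariski dense leaf is of class $\cC$, then $\Sigma=M$.
\end{stated}

In order two, Casale's implication becomes an equivalence (Theorem \ref{two}). With the known computations of groupoids, we obtain:

\begin{stated}{Corollary \ref{painleve}}
No solution of $P_{\rm I}$ is of class $\cR_1$ near any point. The same holds for every solution with $t,u,u'$ algebraically independent of $P_{\rm II}(0)$, of $P_{\rm VI}$ outside Picard's parameters, and of each Painlev\'e equation with very general parameters.
\end{stated}

We do not give an algorithm computing $\gal(L)$, nor a criterion for the narrower Nishioka--Umemura notion.

\subsection{Organization of the article}

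Section \ref{s2} recalls the transverse frames of a foliation. Section \ref{s3} defines $\gal(L)$ and identifies its open subalgebras with algebraic foliations. Section \ref{s4} proves the criterion and Section \ref{s5} the specialization theorem. Section \ref{s6} contains the applications.

Several ideas are borrowed. Integration along a chain of subgroups goes back to Lie, Drach and Vessiot. The use of a dense leaf to make invariant objects constant is also the mechanism of \cite{BCFN}. The nested manifolds of \S\ref{nested} are modelled on those of Khovanskii \cite{Khovanskii} and Lion--Speissegger \cite{LS}. The comparison of special and general leaves is in the spirit of \cite{CasaleMR,CD}.

\section{Spaces of transverse frames}\label{s2}

Varieties are complex and algebraic. A \emph{foliation} on a smooth variety is an involutive algebraic subbundle of its tangent bundle. A \emph{rational foliation} is a foliation on a dense open subset. A \emph{leaf} is a germ of leaf, represented by a small connected manifold. A point is \emph{very general} if it avoids a suitable countable union of proper subvarieties. A one-form $\omega$ with values in a Lie algebra is \emph{flat} on a manifold or a distribution if $d\omega+\frac12[\omega,\omega]$ vanishes there.

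\subsection{Zariski closures of leaves}

\begin{lemma}\label{closure}
Let $D$ be an algebraic subbundle of the tangent bundle of a smooth variety, and $L$ a connected analytic submanifold with $TL=D|_L$. The Zariski closure $Z$ of $L$ is irreducible and smooth along $L$. If an algebraic one-form $\omega$ vanishes on $D$, then $d\omega$ vanishes on $D$ at every point of $Z$. The bundle $D$ induces a foliation on the smooth part of $Z$, and a rational map on $Z$ that is constant on its leaves is constant.
\end{lemma}

\begin{proof}
A regular function vanishes on $Z$ if and only if it vanishes on $L$. So the ideal of $Z$ is prime and stable under the sections of $D$. Since $\omega$ vanishes on $L$, the form $d\omega$ vanishes on $D$ along $L$, hence along $Z$. This gives involutivity. The local flows of sections of $D$ preserve $Z$ and its singular locus, and they are transitive on $L$. As $L$ is dense, it does not meet that locus. The last assertion also follows from density.
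\end{proof}

\begin{theorem}[Bonnet {\cite[Theorem 1.1]{Bonnet}}]\label{bonnet}
Consider a foliation on a smooth irreducible variety $N$. Let $\pi:N\dashrightarrow B$ be a dominant rational map such that $\pi^*\C(B)$ is the field of rational first integrals. For very general $p\in N$, the leaf through $p$ and the fibre of $\pi$ through $p$ have the same Zariski closure.
\end{theorem}

\subsection{The principal bundle of transverse frames}

Let $\F$ be a foliation of codimension $q$ on a smooth irreducible variety $M$.

\begin{definition}
A \emph{transverse frame of order $k$} at $x$ is the $k$-jet of a submersion $u:(M,x)\to(\C^q,0)$ that is constant on the leaves. These frames form the space $R_k$, and $R=\varprojlim R_k$.
\end{definition}

The space $R_k$ is a subvariety of the space of $k$-jets of maps $M\to\C^q$. It is a principal bundle over $R_0=M$ under the connected group $\Gamma_k$ of $k$-jets of automorphisms of $(\C^q,0)$. The manifolds $\{j^k_yu : u(y)=0\}$ are the leaves of a $\Gamma_k$-invariant foliation $\F_k$ on $R_k$. It is spanned by the natural lifts of the sections of $\F$. For a vector field, it is the transverse variational equation of order $k$.

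\subsection{The canonical form}

Write $\w=W_q$. Let $\w^k$ consist of the fields whose $k$-jet at $0$ vanishes, and put $J^k=\w/\w^k$. The $\w^k$ define a linearly compact topology, and $[\w^k,\w^l]\subset\w^{k+l}$. We use three standard facts \cite{G68}. A closed subspace of finite codimension is open. Continuous linear maps send closed subspaces to closed subspaces. A decreasing sequence of closed subspaces with zero intersection eventually enters any open subspace.

Let $(x_s,u_s)$ be a holomorphic family of submersions as above. The derivative $\partial_su_s$ at $s=0$ is constant on the leaves, so it equals $v\circ u_0$ for a vector field $v$ on $(\C^q,0)$. The $k$-jet of $v$ is an algebraic function of $j^{k+1}u_0$ and of the tangent vector to the curve $j^k_{x_s}u_s$. This defines the classical canonical form $\theta_k$, an algebraic one-form on $R_{k+1}$ with values in $J^k$. At each point it factors through a surjection $TR_k\to J^k$ with kernel $\F_k$. The $\theta_k$ are compatible and define a $\w$-valued form $\theta$ on $R$.

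In a two-parameter family, write $\partial_au=v\circ u$ and $\partial_bu=w\circ u$. Equality of the mixed derivatives gives $\partial_aw-\partial_bv+[v,w]=0$, that is,
\begin{equation}\label{MC}
d\theta+\tfrac12[\theta,\theta]=0 .
\end{equation}
Since $\theta$ vanishes on the lifts of the sections of $\F$, it follows that their flows preserve $\theta$.

\section{The Galois algebra}\label{s3}

\subsection{Definition}

Fix a leaf $L$ through $x$ and a frame $r=(r_k)\in R$ above $x$. Let $L_k$ be the leaf of $\F_k$ through $r_k$, and $P_k$ its Zariski closure. The projection $L_{k+1}\to L_k$ is an isomorphism, so $P_{k+1}\to P_k$ is dominant.

\begin{proposition}\label{algebra}
There is a unique closed Lie subalgebra $\g=\g(r)$ of $\w$ whose image $\g_k$ in $J^k$ satisfies $\theta_k(TP_k)=\g_k$ at every point of $P_{k+1}$ lying above a smooth point of $P_k$.
\end{proposition}

\begin{proof}
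The space $\theta_k(TP_k)$ has dimension $\dim P_k-\dim L$. It defines a morphism from an open subset of $P_{k+1}$ to a Grassmannian. The flows along the leaves preserve $P_k$ and $\theta_k$, so this morphism is constant by Lemma \ref{closure}. Call its value $\g_k$. Since $P_{k+1}\to P_k$ is generically a submersion, $\g_{k+1}$ maps onto $\g_k$. Put $\g=\varprojlim\g_k$. If a linear form $\lambda$ on $J^k$ kills $\g_k$, then $\lambda\circ\theta_k$ vanishes on $P_{k+1}$, and so does its differential. By \eqref{MC}, $\lambda([v,w])=0$ for all $v,w\in\g$.
\end{proof}

Moving $r$ along its leaf does not change $\g(r)$. Changing the frame above $x$ conjugates it by a formal change of coordinates. We write $\g^k=\g\cap\w^k$. If $L$ is Zariski dense in $M$, then $\g$ is \emph{transitive}, that is, $\g_0=\C^q$.

\begin{definition}
The \emph{Galois algebra} $\gal(L)$ is the transitive algebra $\g(r)$ obtained after replacing $M$ by the smooth part of the Zariski closure of $L$.
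\end{definition}

\subsection{The Galois correspondence}

Let $P_{k+1}^\circ$ be the set of smooth points of $P_{k+1}$ at which $\theta_k:TP_{k+1}\to\g_k$ is onto. It is open and contains $L_{k+1}$. For a subalgebra $\g^k\subset\h\subset\g$, put $\F_\h=\theta_k^{-1}(\h/\g^k)\subset TP^\circ_{k+1}$.

\begin{proposition}\label{corr}
\leavevmode
\begin{enumerate}
\item $\F_\h$ is a foliation containing $\F_{k+1}$. If $\h'\supset\g^k$ is an ideal of $\h$, the $\h/\h'$-valued form induced by $\theta$ is flat on $\F_\h$.
\item Every rational foliation $\G\supset\F_k$ on $P_k$ pulls back to $\F_\h$ for a unique subalgebra $\h\supset\g^k$.
\item Let $\omega$ be a rational one-form on $P_k$ with values in a finite-dimensional Lie algebra $\fa$. If $\omega$ vanishes on $\F_k$ and is flat on $\G$, then $\omega=\varphi\circ\theta$ on $\G$ for a continuous homomorphism $\varphi:\h\to\fa$.
\end{enumerate}
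\end{proposition}

\begin{proof}
Let $\h$ be any subspace with $\g^k\subset\h\subset\g$. The distribution $\F_\h$ is defined by the forms $\lambda\circ\theta$ with $\lambda(\h)=0$, and $d(\lambda\circ\theta)=-\frac12\lambda([\theta,\theta])$. So $\F_\h$ is involutive if and only if $\h$ is a subalgebra. With \eqref{MC}, this proves (1).

In (2), the flows along $\F_k$ preserve $\G$ and $\theta$. So the rational map $\theta_k(\G)$ from $P_{k+1}$ to a Grassmannian is constant by Lemma \ref{closure}. Take for $\h$ the preimage of its value in $\g$.

In (3), at a general point $p$ of $P_{k+1}$ we have $\omega=\varphi_p\circ\theta_k$ on $\G$ for a unique linear map $\varphi_p:\h/\g^k\to\fa$. For a section $X$ of $\F_k$, the Lie derivative $\mathcal L_X\omega=i_Xd\omega$ equals $-[\omega(X),\omega]=0$ on $\G$. So $\varphi_p$ is constant on the leaves, hence constant. Flatness and \eqref{MC} then give $[\varphi v,\varphi w]=\varphi[v,w]$.
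\end{proof}

\subsection{Projection and restriction}

The first statement below is a version, for a single leaf, of the projection theorem of \cite[\S4.2]{CD}.

\begin{theorem}\label{proj}
\leavevmode
\begin{enumerate}
\item If a morphism $\pi$ maps a leaf $L$ submersively onto a leaf $L'$ of another foliation, then $\gal(L')$ is a quotient of $\gal(L)$.
\item $\gal(L)$ is a quotient of $\g(r)$. If $x$ is very general, then for a suitable frame $u=(u',u'')$ every element of $\g(r)$ has the form $v'(u',u'')\partial_{u'}$, and the quotient map sends it to $v'(u',0)\partial_{u'}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) We may assume that $L$ and $L'$ are dense in $M$ and $M'$. Then $\pi$ is dominant and $d\pi$ maps $\F$ into $\F'$. Moving $x$ along $L$ and shrinking $M$, we may assume that $\pi$ is a submersion. Consider the frames $u=(u'\circ\pi,u'')$, where $u'$ is a frame of $\F'$. Their $k$-jets form a locally closed subvariety of $R_k$, on which $u\mapsto u'$ is a morphism $\rho_k$. Choose $r$ of this form. Then the subvariety contains $L_k$, and $\rho_k$ maps $L_k$ onto $L'_k$.

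By the definition of $\theta$, on such frames it takes values of the form $v'(u')\partial_{u'}+v''(u',u'')\partial_{u''}$, and $\rho^*\theta'=v'(u')\partial_{u'}$. Since $\rho_k:P_k\dashrightarrow P'_k$ is dominant, the homomorphism $v\mapsto v'(u')\partial_{u'}$ maps $\g_k$ onto $\g'_k$ for all $k$. Its image is closed, so it is $\gal(L')$.

(2) The closure $Z$ of $L$ is smooth at $x$ and is a union of leaves. So there is a frame $u=(u',u'')$ with $Z=\{u''=0\}$ near $x$. Argue as in (1) with the frames at smooth points of $Z$ whose component $u''$ vanishes on $Z$, and with $\rho_k(u)=u'|_Z$. On these frames $\theta$ takes values tangent to $\{u''=0\}$, and $\rho^*\theta'$ is their restriction to this subspace.

If $x$ is very general, Theorem \ref{bonnet} gives rational first integrals $H=(H_1,\dots,H_c)$, submersive at $x$, with $Z=\{H=0\}$ near $x$. We can then use only the frames with $u''=H$. On them the component $v''$ vanishes.
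\end{proof}

\subsection{Comparison with the Galois groupoid}\label{compare}

Apply Theorem \ref{bonnet} to $\F_k$, and restrict the resulting map to a submersion $\pi_k:U_k\to B_k$ on a dense open subset of $R_k$. The formula
\[
\gamma_k=\theta_k(\ker d\pi_k)
\]
defines a morphism from the preimage of $U_k$ in $R_{k+1}$ to a Grassmannian of $J^k$. It is constant on the leaves.

Call a frame $r$ \emph{general} if, for all $k$, we have $r_k\in U_k$ and $\g_k(r)=\gamma_k(r_{k+1})$. By Theorem \ref{bonnet}, this holds outside countably many proper subvarieties of the $R_k$. Hence, above a very general $x$, the general frames have dense image in the fibre of each $R_k$.

For general $r$, the algebra $\g(r)$ thus consists of the formal vector fields that preserve the rational first integrals of all the $\F_k$. The Galois groupoid is the groupoid preserving the differential invariants \cite{Malgrange}, \cite[\S3]{CD}, so $\g(r)$ is its transverse Lie algebra. We shall need only the following consequence.

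Let $X$ be the vector field of a rational equation $u''=A(t,u,u')$, and suppose that it preserves a nonzero rational three-form. Let $Gal(X)$ be its Galois groupoid, and $Vol(X)$ the groupoid of jets preserving $dt$, $X$ and this form.

\begin{lemma}\label{vol}
If $Gal(X)=Vol(X)$, then for general $r$ the algebra $\g(r)$ is transitive and contains a closed subalgebra isomorphic to $S_2$.
\end{lemma}

\begin{proof}
A general frame $e:(\C^3,0)\to M$ determines a transverse frame $u$ by the condition $u\circ e(0,\epsilon_1,\epsilon_2)=(\epsilon_1,\epsilon_2)$. On $k$-jets this is a dominant rational map, and it commutes with the local maps that preserve $X$. So a rational first integral of $\F_k$ pulls back to a first integral of the prolongation of $X$. By \cite[\S3]{CD}, it is invariant under $Gal(X)$.

Take local coordinates $(t,z_1,z_2)$ in which $X=\partial_t$ and the three-form is $dt\wedge dz_1\wedge dz_2$. Then $Vol(X)$ contains $(t,z)\mapsto(t,\phi(z))$ for every area-preserving $\phi$. Hence $\gamma_k(r_{k+1})$ contains the $k$-jets of all divergence-free fields, written in the frame $r$.
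\end{proof}

\section{The reducibility theorem}\label{s4}

\subsection{Chains of subalgebras}

In this subsection, Lie algebras are closed subquotients of some $W_q$. \emph{Simple} means non-abelian and without proper nonzero closed ideals. We give the three kinds of integration an algebraic counterpart.

\begin{definition}
A \emph{$\cC$-chain} in $\g$ is a finite sequence of open subalgebras $\g=\h_0\supset\h_1\supset\dots\supset\h_l$ in which each step is of a kind allowed in $\cC$:
\begin{itemize}
\item[(Q)] $\h_i$ is an ideal of codimension at most one in $\h_{i-1}$;
\item[(Lin)] $\h_i$ is an ideal of $\h_{i-1}$;
\item[(O$_d$)] $\h_i$ has codimension at most $d$ in $\h_{i-1}$.
\end{itemize}
We call $\g$ \emph{$\cC$-solvable} if every open subspace contains the last term of some $\cC$-chain.
\end{definition}

The intersection of a $\cC$-chain with a closed subalgebra is a $\cC$-chain. So are its image and its preimage under a continuous surjective homomorphism. Hence closed subquotients of a $\cC$-solvable algebra are $\cC$-solvable.

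For an open subalgebra $\h$ of $\g$, put $D\h=\{v\in\h : [v,\g]\subset\h\}$. This is the kernel of the action of $\h$ on $\g/\h$, and it is open. If $\g\subset\w$ is transitive, then $D\g^k=\g^{k+1}$.

\begin{lemma}\label{short}
A closed subalgebra $\g\subset\w$ is $\cC$-solvable if some $\cC$-chain ends inside $\g^1$. If $\g$ is transitive, it is enough that some $\cC$-chain ends inside $\g^0$.
\end{lemma}

\begin{proof}
If $\h\subset\g^1$, then $\h/(\h\cap\g^k)$ is nilpotent and finite-dimensional. So steps (Q) lead from $\h$ into $\g^k$.

Now let $\g$ be transitive, and let a chain $(\h_i)$ end at $\h\subset\g^0$. Since $D\h\subset\g^1$, it suffices to continue the chain to $D\h$. If (Lin) is allowed, this takes one step. Otherwise all steps have codimension at most $d$, where $d=1$ for $\cQ$. The subspaces $\h_i/\h$ form an $\h$-stable flag of $\g/\h$ with quotients of dimension at most $d$. Refine it to a complete flag, and pass successively to the stabilizers of its members, starting with the smallest. Each time we stabilize a line in a space of dimension at most $d$, so the codimension is at most $d-1$. The last algebra acts on $\g/\h$ by triangular matrices, and steps (Q) lead from it to $D\h$.
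\end{proof}

We use Cartan's classification \cite{Cartan,G70} in the following form. \emph{Let $\fa$ be an infinite-dimensional linearly compact Lie algebra with a maximal open subalgebra of codimension $n$ that contains no nonzero ideal. Then $\fa$ is one of $W_n,S_n,H_n,K_n$, or the extension of $S_n$ or $H_n$ by the Euler field, and the subalgebra is the isotropy algebra.} These six are the \emph{infinite primitive algebras in $n$ variables}. The first four are simple.

\begin{lemma}\label{delta}
If $\s$ is $W_n$, $S_n$, $H_n$ or $K_n$, then $\delta(\s)=n$.
\end{lemma}

\begin{proof}
The isotropy algebra $\s^0$ has codimension $n$. Let $\h$ be a proper open subalgebra of codimension $m$. By the realization theorem \cite{GS}, $\s$ embeds in $W_m$ as a transitive algebra with isotropy $\h$. So $D^k\h$ has codimension $O(k^m)$, and $\bigcap_kD^k\h=0$. Hence $D^{k_0}\h\subset\s^0$ for some $k_0$, and $D^{k_0+k}\h\subset\s^k$ for all $k$. The codimension of $\s^k$ grows like $k^n$, so $m\ge n$.
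\end{proof}

\begin{proposition}\label{simple}
A transitive algebra $\g\subset\w$ is
\begin{enumerate}
\item $\cR_d$-solvable if and only if none of $W_n,S_n,H_n,K_n$ with $n>d$ is a closed subquotient;
\item $\cO_d$-solvable if and only if $\delta(\s)\le d$ for every simple closed subquotient $\s$;
\item $\cQ$-solvable if and only if it has no simple closed subquotient.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\s$ be simple and $\cC$-solvable, and consider the first nontrivial step of a chain. It cannot be of kind (Q). If it is of kind (Lin), then $\s$ is finite-dimensional. If it is of kind (O$_d$), then $\delta(\s)\le d$. With Lemma \ref{delta}, this shows that the conditions are necessary.

Conversely, choose a maximal sequence of subalgebras from $\g$ down to $\g^0$, and let $\h\supset\h'$ be two consecutive terms. It suffices to find a $\cC$-chain in $\h$ that ends inside $\h'$. Indeed, such chains can be concatenated by taking intersections, and Lemma \ref{short} then applies. Let $\fa$ be the quotient of $\h$ by its largest ideal contained in $\h'$.

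If $\fa$ is infinite-dimensional, it is an infinite primitive algebra in $n=\dim\h/\h'$ variables. It contains one of $W_n,S_n,H_n,K_n$. This is excluded in case (3). In cases (1) and (2) the hypothesis gives $n\le d$, so $\h\supset\h'$ is an allowed step.

If $\fa$ is finite-dimensional, we find a chain from $\fa$ to $0$. In case (1), one step is enough. In the other cases we use induction on the dimension. A nonzero finite-dimensional Lie algebra has either a one-dimensional quotient, which gives a step (Q), or a simple quotient $\s$. The second possibility is excluded in case (3). In case (2) it gives a step of codimension $\delta(\s)\le d$.
\end{proof}

\subsection{Nested integral manifolds}\label{nested}

We now put the functions of class $\cC$ in a normal form.

\begin{definition}
A germ $N$ of submanifold of $(\C^m,p)$ is \emph{$\cC$-nested} if there are germs of submanifolds $\C^m=N_0\supset N_1\supset\dots\supset N_l=N$ and rational one-forms $\omega_1,\dots,\omega_l$, regular at $p$, with the following properties. The form $\omega_i$ maps $T_pN_{i-1}$ onto a vector space $\fa_i$. We have $TN_i=TN_{i-1}\cap\ker\omega_i$ along $N_i$. Finally, each $\omega_i$ is of a kind allowed in $\cC$:
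\begin{itemize}
\item[(Q)] $\dim\fa_i\le1$ and $\omega_i$ is closed on $N_{i-1}$;
\item[(Lin)] $\fa_i$ is a Lie algebra and $\omega_i$ is flat on $N_{i-1}$;
\item[(O$_d$)] $\dim\fa_i\le d$.
\end{itemize}
\end{definition}

A product of $\cC$-nested manifolds is $\cC$-nested. Imposing a polynomial equation $h=0$ with $dh\neq0$ on $T_pN$ is a step (Q).

\begin{proposition}\label{normal}
\leavevmode
\begin{enumerate}
\item A $\cC$-nested manifold is of class $\cC$.
\item If $f$ is a map with components in $\cC$, there are a $\cC$-nested manifold $N$ and linear maps $x,y$ such that $x|_N$ is an isomorphism onto the source of $f$ and $y=f\circ x$ on $N$.
\item The class $\cC$ is stable under partial derivatives.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose that $N_{i-1}$ is the graph of a map with components in $\cC$, and let $\phi(x)$ be the corresponding parametrization. As $TN_{i-1}$ is the common kernel of $\omega_1,\dots,\omega_{i-1}$, the derivatives of $\phi$ are rational functions of $\phi$, regular at $p$. So $\omega=\phi^*\omega_i$ has coefficients in $\cC$. Put $e=\dim\fa_i$.

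For a step (O$_d$), solve $\omega=0$ for the differentials of $e$ of the coordinates. This exhibits $N_i$ as the graph of a solution of a system (O$_d$). For a step (Q), $N_i$ is a level set of a primitive of $\omega$. For a step (Lin), embed $\fa_i$ in a matrix algebra by Ado's theorem. By flatness, $dY=-\omega Y$ has an invertible solution, and $N_i$ is the level set of $e$ entries of $Y$ with independent differentials. In the last two cases, the implicit function theorem shows that $N_i$ is a graph of class $\cC$.

(2) We check that the maps admitting such a presentation $(N,x,y)$ are stable under all the operations. Graphs of polynomials are nested. To pair two maps, impose $x=x'$ on $N\times N'$. To compose them, impose $y=x'$. To define an implicit function, impose $y=0$ on $N$. In each case the equations have independent differentials.

For (O$_d$), take a presentation $N$ of the coefficients $f_j$. Then $x$, $y$ and the $f_j$ are linear functions on $N$, and we add the form $dy-\sum f_jdx_j$. For (Q), take a presentation $N$ of the coefficients of $\omega$, and add the form $dy-\omega$ on $N\times\C$. For (Lin), let $Y_0$ be the given solution. On the product of a presentation of $\Omega$ with the space of matrices, add the form $Y^{-1}(dY-\Omega Y)$. It equals $G^{-1}dG$ with $G=Y_0^{-1}Y$, so it is flat.

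(3) By (1), the map $(x|_N)^{-1}$ in (2) has components in $\cC$. As in (1), its derivatives are rational functions of these components, regular at $p$.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{main}
A leaf $L$ of an algebraic foliation is of class $\cC$ if and only if $\gal(L)$ is $\cC$-solvable, that is, if and only if $\gal(L)$ satisfies the corresponding condition of Proposition \ref{simple}. If this holds and $L$ is Zariski dense in $M$, then the leaves through a dense Zariski open subset of $M$ are of class $\cC$.
\end{theorem}

\begin{proof}
\emph{Necessity.} By Proposition \ref{normal}(2), a linear map sends a $\cC$-nested manifold $N$ isomorphically onto $L$. The kernels $D_i=\ker\omega_1\cap\dots\cap\ker\omega_i$ are subbundles on a Zariski neighbourhood of $p$, and $TN_i=D_i$ along $N_i$. Let $Z$ be the Zariski closure of $N$. By Lemma \ref{closure}, $N$ is a dense leaf of the foliation induced by $D_l$ on the smooth part of $Z$. By Theorem \ref{proj}(1), it suffices to prove that $\g=\gal(N)$ is $\cC$-solvable.

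The variety $Z$ lies in the closure of $N_i$. So, by Lemma \ref{closure}, the forms $d\omega_1,\dots,d\omega_i$ vanish on $D_i$ at the points of $Z$. Hence $\G_i=D_i\cap TZ$ is a rational foliation on $Z$. In the same way, if $\omega_i$ is flat on $N_{i-1}$, then it is flat on $D_{i-1}$ at the points of $Z$, and so on $\G_{i-1}$.

Apply Proposition \ref{corr}(2) with $k=0$. The flag $TZ=\G_0\supset\dots\supset\G_l$ corresponds to subalgebras $\g=\h_0\supset\dots\supset\h_l=\g^0$. Since $\G_i$ is the kernel of $\omega_i$ on $\G_{i-1}$, we have $\dim\h_{i-1}/\h_i\le\dim\fa_i$. If $\omega_i$ is of kind (Q) or (Lin), then $\h_i$ is the kernel of a homomorphism $\h_{i-1}\to\fa_i$ by Proposition \ref{corr}(3), so it is an ideal. Thus $(\h_i)$ is a $\cC$-chain ending at $\g^0$, and Lemma \ref{short} applies.

\emph{Sufficiency.} We may assume that $L$ is dense in $M$. Let $(\h_i)$ be a $\cC$-chain in $\g=\gal(L)$ with $\h_l\subset\g^0$, and choose $k$ with $\g^k\subset\h_l$. Extend the projection $\h_{i-1}/\g^k\to\h_{i-1}/\h_i$ to a linear map $\lambda_i$ on $\g_k$, and put $\omega_i=\lambda_i\circ\theta_k$. On $P^\circ_{k+1}$, the common kernel of $\omega_1,\dots,\omega_i$ is the foliation $\F_{\h_i}$. By Proposition \ref{corr}(1), $\omega_i$ is flat on $\F_{\h_{i-1}}$ whenever $\h_i$ is an ideal of $\h_{i-1}$.

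Let $p$ be any point of $P^\circ_{k+1}$. In an affine chart, $P_{k+1}$ is cut out near $p$ by polynomials with independent differentials, and the $\omega_i$ extend to ambient forms regular at $p$. These equations, followed by the $\omega_i$, show that the leaf $N$ of $\F_{\h_l}$ through $p$ is $\cC$-nested. So $N$ is of class $\cC$.

The projection to $M$ maps $\F_{\h_l}$ into $\F$, because $\h_l\subset\g^0$. It maps it onto $\F$, because $\F_{\h_l}\supset\F_{k+1}$. So $N$ projects submersively onto a leaf of $\F$. Restricting a parametrization of $N$ to a suitable affine subspace shows that this leaf is of class $\cC$. For $p=r_{k+1}$, the leaf is $L$. As $p$ varies, its image covers a dense open subset of $M$.
\end{proof}

\section{The specialization theorem}\label{s5}

We first show that the algebra of any frame is contained in every limit of general algebras. We keep the notation of \S\ref{compare}.

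\begin{lemma}\label{limit}
Let $r$ be any frame. If $(r_{k+1},V)$ lies in the Zariski closure of the graph of $\gamma_k$, then $\g_k(r)\subset V$.
\end{lemma}

\begin{proof}
Choose a smooth irreducible curve $C$ with a local coordinate $s$, and a morphism $s\mapsto(r(s),V(s))$ that takes the value $(r_{k+1},V)$ at $s=0$ and lands in the graph for $s\ne0$. For small $s$, the leaves through the points $(r(s),s)$ sweep out the holomorphic image of a polydisc in $R_{k+1}\times C$. Its Zariski closure $\mathcal P$ is irreducible, dominates $C$, and contains $P_{k+1}\times\{0\}$.

The maps $\pi_k$ and $\gamma_k$ are constant on the leaves. So a general point $(p,s)$ of $\mathcal P$ satisfies
\[
\pi_k(p)=\pi_k(r(s)),\qquad \gamma_k(p)=V(s).
\]
Let $\lambda$ be a linear form on $J^k$ that kills $V$. Extend it to a family $\lambda(s)$, regular at $0$, that kills $V(s)$. The form $\alpha=\lambda(s)\circ\theta_k$ is regular along $s=0$. At a general point of $\mathcal P$, a tangent vector killed by $ds$ is killed by $d\pi_k$, hence by $\alpha$. Thus $\alpha\wedge ds=0$ on $\mathcal P$.

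Blow up $P_{k+1}\times\{0\}$ in $\mathcal P$ and normalize. Let $E$ be a component of the exceptional divisor that dominates $P_{k+1}$. Near a general point of $E$ there is a local equation $e$ of $E$ with $s=e^m$, $m\ge1$. Then $\alpha\wedge de=0$, so $\alpha$ restricts to zero on $E$. As $E\to P_{k+1}$ is generically a submersion, $\lambda\circ\theta_k$ vanishes on $P_{k+1}$. Hence $\lambda(\g_k(r))=0$.
\end{proof}

\begin{theorem}\label{special}
Let $\F$ be a foliation on a smooth irreducible variety $M$, and let $\Sigma$ be the set of points whose leaf is of class $\cC$. Either $\Sigma=M$, or $\Sigma$ lies in a countable union of proper subvarieties. If one Zariski dense leaf is of class $\cC$, then $\Sigma=M$.
\end{theorem}

\begin{proof}
The last assertion follows from the first and from Theorem \ref{main}. Suppose that $\Sigma$ lies in no countable union of proper subvarieties.

\emph{Chains at general frames.} Let $x\in\Sigma$ be very general, and take the frame of Theorem \ref{proj}(2). By Theorem \ref{main}, $\gal(L)$ has a $\cC$-chain whose last term consists of fields with zero one-jet. Its preimage in $\g(r)$ ends in an algebra of fields with one-jet of the form $(Bu'')\partial_{u'}$. These linear fields commute, so steps (Q) continue the chain into $\w^1$. By conjugation, there is such a chain for every frame above $x$.

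Define the \emph{type} of a chain $(\h_i)_{0\le i\le l}$ to be the kinds and codimensions of its steps, together with an integer $k_0\geq1$ such that $\g^{k_0}\subset\h_l$. There are countably many types. So one type occurs above a Zariski dense set of very general points. Let $S$ be the set of general frames above these points. It has dense image in each $R_k$. For each $r\in S$, choose a chain of this type in $\g(r)$ ending inside $\w^1$.

\emph{Passing to the limit.} For $j\ge k_0$, let $V_i^j$ be the image of $\h_i$ in $J^j$. Its dimension does not depend on $r\in S$. The following conditions are closed:
\begin{enumerate}
\item[(a)] $V_i^j\subset V_{i-1}^j$, the space $V_i^{j+1}$ maps into $V_i^j$, and $V_l^j\subset\w^1/\w^j$;
\item[(b)] $[V_i^{j+1},V_i^{j+1}]\subset V_i^j$, and $[V_{i-1}^{j+1},V_i^{j+1}]\subset V_i^j$ for the steps (Q) and (Lin);
\item[(c)] $(r_{j+1},V_0^j)$ lies in the closure of the graph of $\gamma_j$.
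\end{enumerate}
For $k\geq k_0$, let $Y_k$ be the Zariski closure of the set of tuples $(r_{k+1},(V_i^j)_{j\le k})$, $r\in S$, in the product of $R_{k+1}$ with Grassmannians. The map $Y_k\to R_{k+1}$ is proper and dominant, hence onto.

Now let $r$ be a frame above an arbitrary point of $M$. The fibres of the $Y_k$ above $r$ form a projective system of nonempty compact sets. An element of the limit is a family $(V_i^j)$ that satisfies (a), (b) and (c). Let $\h_i$ be the set of fields in $\w$ whose $j$-jet lies in $V_i^j$ for all $j$. By (a) and (b), the $\h_i$ are decreasing closed subalgebras, $\h_l\subset\w^1$, and $\h_i$ is an ideal of $\h_{i-1}$ for the steps (Q) and (Lin).

A finite-dimensional subspace of $\h_{i-1}$ that meets $\h_i$ trivially injects into $V_{i-1}^j/V_i^j$ for large $j$. So the codimensions have not increased, and $(\h_i)$ is a $\cC$-chain in $\h_0$. By (c) and Lemma \ref{limit}, $\g(r)\subset\h_0$. Lemma \ref{short} shows that $\h_0$ is $\cC$-solvable, hence so is $\g(r)$. By Theorems \ref{proj}(2) and \ref{main}, the leaf is of class $\cC$.
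\end{proof}

\begin{corollary}\label{family}
Let $M\to B$ be a smooth morphism with connected fibres between smooth irreducible varieties. Let $X$ be a nowhere vanishing vector field tangent to the fibres. If one trajectory in one fibre is not of class $\cC$, then for very general $b$ no trajectory that is Zariski dense in $M_b$ is of class $\cC$.
\end{corollary}

\begin{proof}
The set $\Sigma$ lies in a countable union of proper subvarieties, so it does not contain a very general fibre $M_b$. Apply the last assertion of Theorem \ref{special} to $M_b$.
\end{proof}

The analogous statement in \cite[\S5.2]{CD} concerns order two. It requires an invariant volume form and a special fibre of differential type two, and it is observed there that Nishioka--Umemura irreducibility of that fibre cannot replace this hypothesis.

\section{Applications}\label{s6}

\subsection{Equations of arbitrary order}

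\begin{corollary}\label{primitive}
Let $L$ be a leaf of codimension $n\ge1$ in its Zariski closure. Then $L$ is not of class $\cR_{n-1}$ if and only if $\gal(L)$ is an infinite primitive algebra in $n$ variables.
\end{corollary}

\begin{proof}
Put $\g=\gal(L)$. If there is a subalgebra strictly between $\g$ and $\g^0$, we have a chain with two steps of codimension less than $n$. If $\g$ is finite-dimensional, then $\g\supset0$ is a step (Lin). In both cases $\g$ is $\cR_{n-1}$-solvable by Lemma \ref{short}. In the remaining case $\g$ is infinite primitive in $n$ variables, and it is not $\cR_{n-1}$-solvable by Proposition \ref{simple}. Theorem \ref{main} concludes.
\end{proof}

\begin{proposition}\label{strict}
Let $v_1,\dots,v_m$ be the monomial vector fields of degree at most three on $\C^n$. For $\epsilon$ outside a countable set, the system
\[
\frac{dy}{dt}=\epsilon\sum_{i=1}^m\frac{v_i(y)}{t-i}
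\]
has Zariski dense solutions, and none of them is of class $\cR_{n-1}$. In particular $\cO_n\not\subset\cR_{n-1}$.
\end{proposition}

\begin{proof}
The $v_i$ generate the Lie algebra of polynomial vector fields. Indeed, brackets with $y_j^2\partial_j$ give all the $y_j^k\partial_j$, and brackets with the $y_i\partial_j$ then give all the monomials.

The space $R_k$ is the product of the $t$-line, minus $\{1,\dots,m\}$, with the space of $k$-frames of $\C^n$. The foliation $\F_k$ is spanned by $\partial_t+\epsilon\sum v_i^{(k)}/(t-i)$, where $v^{(k)}$ is the lift of $v$. Regard $\epsilon$ as a further coordinate. Expand a rational first integral as a Laurent series $\sum H_j\epsilon^j$ with $H_j\in\C(R_k)$. Then
\[
\partial_tH_{j+1}=-\sum_i\frac{v_i^{(k)}H_j}{t-i}.
\]
If $H_{j-1}$ is constant, then $H_j$ does not depend on $t$. A derivative has no residues, so $v_i^{(k)}H_j=0$ for all $i$. The lifts of polynomial fields span the tangent spaces of the frame space, so $H_j$ is constant. By induction, every first integral lies in $\C(\epsilon)$.

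By Theorem \ref{bonnet}, for very general $\epsilon$ there is a leaf with $P_k=R_k$ for all $k$. It is dense, and its algebra is $W_n$. Apply Corollary \ref{primitive} and Theorem \ref{special}.
\end{proof}

\begin{example}
Let $L$ be the graph of a fundamental matrix of a linear system $dY=\Omega Y$ over $\C(t)$, with Galois group $G$. The closure of $L$ is generically a $G$-torsor. On it, the flat form $Y^{-1}(dY-\Omega Y)$ has kernel $\F$ and image $\operatorname{Lie}G$. By Proposition \ref{corr}(3), $\operatorname{Lie}G$ is the quotient of $\gal(L)$ by its isotropy algebra. An ideal contained in the isotropy algebra of a transitive algebra is zero, so $\gal(L)=\operatorname{Lie}G$.

If $G=SL_n$ with $n\geq2$, then $\delta(\mathfrak{sl}_n)=n-1$, and the stabilizers of a flag give an $\cO_{n-1}$-chain down to a solvable algebra. So $n-1$ is the least $d$ for which $L$ is of class $\cO_d$. The bound of \cite[Theorem C]{FJN}, obtained there for $GL_n$ and explicit towers, is thus not improved by implicit functions.
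\end{example}

\subsection{Equations of the second order}

The \emph{differential type} of $Gal(X)$ is the degree of growth in $k$ of the dimension of its space of $k$-jets.

\begin{theorem}\label{two}
Let $X$ be the vector field of a rational equation $u''=A(t,u,u')$, and suppose that it preserves a nonzero rational three-form. Let $u$ be a solution with $t,u,u'$ algebraically independent. The following are equivalent:
\begin{enumerate}
\item $u$ is not of class $\cR_1$ near any point;
\item $Gal(X)$ has differential type two;
\item $Gal(X)=Vol(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
A germ of class $\cR_1$ remains so at nearby points, so we may work where $A$ is regular. By Proposition \ref{normal}(3), $u$ is of class $\cR_1$ if and only if the dense leaf $(t,u,u')$ is.

By \cite[\S5.1]{CD}, the differential type is at most two, and (2) implies (3).

Assume (3). By Lemma \ref{vol} and Theorem \ref{main}, a very general leaf is not of class $\cR_1$. By Theorem \ref{special}, no dense leaf is. This gives (1).

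Assume (1). By Theorem \ref{special}, a very general leaf is not of class $\cR_1$. By Corollary \ref{primitive}, it is dense and its algebra is infinite primitive in two variables. So $\dim P_k$ grows like $k^2$. Under the map used in Lemma \ref{vol}, the closures of general trajectories of the $k$-th prolongation of $X$ dominate the $P_k$. Their dimension is at most that of the space of $k$-jets of $Gal(X)$ \cite[\S3.2]{CD}. This gives (2).
\end{proof}

\subsection{The Painlev\'e equations}

The equality $Gal(X)=Vol(X)$ is known for $P_{\rm I}$ \cite{CasaleP1}, for $P_{\rm II}(0)$ \cite{CW}, for $P_{\rm VI}$ outside Picard's parameters \cite{CL}, and for each of the six families with very general parameters \cite[\S5.3]{CD}.

\begin{corollary}\label{painleve}
For these equations, no solution with $t,u,u'$ algebraically independent is of class $\cR_1$ near any point. In particular, this holds for every solution of $P_{\rm I}$.
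\end{corollary}

\begin{proof}
Apply Theorem \ref{two}. For $P_{\rm I}$, the functions $t,u,u'$ are algebraically independent for every solution \cite{Nishioka}.
\end{proof}

\end{document}
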